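\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dH}{d_{\mathrm{Haus}}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Rad}{Rad}

\title{The geometry of groups of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $G$ be a finitely generated group of finite asymptotic or virtual cohomological dimension. We show that $G$ has, up to commensurability, a largest almost normal subgroup of type $FP_\infty$, and that quasi-isometries preserve its cosets. The same holds with coarse Poincar\'e duality in place of type $FP_\infty$. No further finiteness property is required of $G$. Our methods also give a coarse de Rham theorem for groups in which the first of these subgroups is finite, and prove quasi-isometric rigidity of the surface group extension $\Gamma_L$ for every infinite, finitely generated, irreducible $L\leq\MCG(\Sigma)$ with no infinite almost normal coarse Poincar\'e duality subgroup. Finally, we show that the finiteness hypothesis in Margolis' theorem on almost normal subgroups can be removed, and that its duality hypothesis cannot.
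\end{abstract}
\maketitle

\section{Introduction}

Gromov's program asks which algebraic features of a finitely generated group can be recovered from its large-scale geometry. Normal subgroups cannot, since there are simple groups quasi-isometric to $F_2\times F_2$ \cite{BM}. Margolis \cite{Mar} proposed a substitute. A subgroup $H\leq G$ is \emph{almost normal}, or commensurated, if it is commensurable to each of its conjugates. Its left cosets, with the Hausdorff metric, then form the \emph{quotient space} $G/H$.

\begin{ques}[{\cite[Question 1.2]{Mar}}]\label{ques}
Let $H$ be almost normal in a finitely generated group $G$. Must every finitely generated group $G'$ quasi-isometric to $G$ have an almost normal subgroup $H'$, with $H'$ and $G'/H'$ quasi-isometric to $H$ and $G/H$?
\end{ques}

Extending a theorem of Mosher--Sageev--Whyte \cite{MSW1}, Margolis gave a positive answer under three hypotheses: $H$ is a coarse $PD_n$ group, $G$ is of type $FP_{n+1}$, and $G/H$ has at least three ends. In this article we show that the \emph{failure} of finiteness properties in $G$ is itself a source of rigidity. This leads to a positive answer that uses none of the three hypotheses, Theorem \ref{thm:main}. We begin with two applications of our methods.

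Finiteness properties and duality are always taken over $\bZ_2$, and a group is of \emph{infinite type} if it is not of type $FP_\infty$. We work with \emph{finite-dimensional} groups, in the sense of Definition \ref{defn:dim}. This class is closed under quasi-isometries and subgroups, and contains every group of finite asymptotic dimension or finite virtual cohomological dimension.

Let $\Sigma$ be a closed hyperbolic surface. Each subgroup $L$ of its extended mapping class group determines an extension $1\to\pi_1(\Sigma)\to\Gamma_L\to L\to1$.

\begin{thm}\label{thm:surface}
Let $L\leq\MCG(\Sigma)$ be infinite, finitely generated and irreducible, with no infinite almost normal coarse Poincar\'e duality subgroup. Then every finitely generated group quasi-isometric to $\Gamma_L$ is, modulo a finite normal subgroup, abstractly commensurable to $\Gamma_L$.
\end{thm}

This conclusion was obtained by Farb--Mosher for non-cyclic Schottky groups \cite{FM}, by Mosher--Whyte for the whole mapping class group \cite{Mos1}, and by Margolis for infinite-ended irreducible groups of type $F_3$ \cite{Mar}. Here $L$ may be one-ended and infinitely presented.

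The second application concerns products. Kapovich--Kleiner--Leeb showed that quasi-isometries preserve product decompositions under coarse curvature assumptions on the factors \cite{KKL}. We replace curvature by an algebraic condition.

\begin{thm}\label{thm:products}
Let $X$ be a finite direct product of finitely generated finite-dimensional groups, none of which has an infinite almost normal subgroup of type $FP_\infty$. Let $A,B,A',B'$ be connected graphs with $A\times B$ quasi-isometric to $X$, and let $f:A\times B\to A'\times B'$ be a quasi-isometry. Then there are quasi-isometries $A\to A_1\times A_2$ and $B\to B_1\times B_2$ with respect to which $f$ is at bounded distance from a product of quasi-isometries
\[A_1\times B_1\to A'\qquad\text{and}\qquad A_2\times B_2\to B'.\]
\end{thm}

Thus a factorisation of $X$ into indecomposable spaces is unique, and is preserved by all quasi-isometries; see Corollary \ref{cor:unique}.

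We now state the main result. Given almost normal subgroups $H\leq G$ and $H'\leq G'$, we say that $f:G\to G'$ is \emph{$C$-fibre-preserving} if $\dH(f(gH),f(g)H')\leq C$ for all $g\in G$. When $H$ and $H'$ are finitely generated, a fibre-preserving quasi-isometry induces quasi-isometries $H\to H'$ and $G/H\to G'/H'$ \cite[\S\S2--3]{Mar}.

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated finite-dimensional group.
\begin{enumerate}
\item There is an almost normal subgroup $\Rad(G)$ of type $FP_\infty$ that contains a finite index subgroup of every almost normal subgroup of type $FP_\infty$.
\item Let $G'$ be any finitely generated group quasi-isometric to $G$. For all $K,A$ there is a $C$ such that every $(K,A)$-quasi-isometry $G\to G'$ is $C$-fibre-preserving with respect to $\Rad(G)$ and $\Rad(G')$.
\end{enumerate}
Both statements remain true if ``type $FP_\infty$'' is replaced by ``coarse Poincar\'e duality''. We denote the resulting subgroup by $\Rad_{PD}(G)$.
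\end{thm}

\begin{cor}\label{cor:extension}
Let $1\to H\to G\to Q\to1$ be an extension with $G$ finitely generated and finite-dimensional. Suppose that either:
\begin{enumerate}
\item $H$ is of type $FP_\infty$ and no infinite almost normal subgroup of $Q$ is; or
\item $H$ is a coarse Poincar\'e duality group and no infinite almost normal subgroup of $Q$ is.
\end{enumerate}
Then $H$ is commensurable to $\Rad(G)$ or $\Rad_{PD}(G)$ respectively. In particular, Question \ref{ques} has a positive answer for $H\leq G$.
\end{cor}

In the first case $H$ can be, for instance, a free group, a hyperbolic group or a mapping class group, and the action of $Q$ on $H$ is arbitrary. When the quotient space has more than one end, we need no assumption on dimension.

\begin{thm}\label{thm:ends}
Let $G$ be a finitely generated group of infinite type, and let $H$ be an almost normal subgroup of type $FP_\infty$ with $e(G/H)\geq2$. Then every quasi-isometry from $G$ to a finitely generated group $G'$ is fibre-preserving with respect to $H$ and some almost normal subgroup $H'\leq G'$ of type $FP_\infty$.
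\end{thm}

Margolis' theorem \cite[Theorems 1.4 and 4.1]{Mar} covers groups of type $FP_\infty$, so together with Theorem \ref{thm:ends} it extends to all finitely generated groups. In contrast, its duality hypothesis cannot be dropped.

\begin{thm}\label{thm:example}
There are quasi-isometric groups $G$ and $G'$, each with a finite 2-dimensional classifying space, such that:
\begin{enumerate}
\item $G$ has a non-trivial finitely generated free almost normal subgroup $H$ with $G/H$ quasi-isometric to $F_2$;
\item no finite index subgroup of $G'$ has a finitely generated almost normal subgroup quasi-isometric to $H$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} says nothing about subgroups of a coarse Poincar\'e duality group. In particular, we do not treat the case of Theorem \ref{thm:surface} in which $L$ is a closed surface group.

The idea of the proof is as follows. A group of infinite type contains cycles of some fixed scale that remain essential at arbitrarily large scales. Such a cycle can be slid along any coarse fibration with uniformly acyclic fibres. As the coefficients are finite, this places the fibres near the stabiliser of its homology class. The key point is that the class can be chosen so that its stabiliser has \emph{smaller dimension}. We may therefore repeat the argument inside the stabiliser, and the process ends at a subgroup of type $FP_\infty$.

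The passage from the possible locations of a class to its stabiliser is Kleiner's mobility set argument, applied to cohomology in \cite{Mar18}. For the statement about $\Rad_{PD}$ we also build on Whyte's use of top-dimensional cycles \cite{Mos1}, the K\"unneth theorem of \cite{Mar19}, and work of Farrell and Margolis \cite{Far,Mar24}. Failure of finite presentability has been exploited in a different way for lamplighters by Genevois--Tessera \cite{GT}. Theorem \ref{thm:products} is a coarse version of the strict refinement property of \cite{CJT}, and has a topological antecedent in the rigidity of products of Menger curves \cite{KKT}.

Section \ref{sec:prelim} fixes notation. Section \ref{sec:dim} gives two criteria for a subgroup to have smaller dimension. In Section \ref{sec:main} we introduce sliding sets and prove Theorems \ref{thm:main}, \ref{thm:ends} and \ref{thm:surface}. Theorems \ref{thm:products} and \ref{thm:example} are proved in Sections \ref{sec:products} and \ref{sec:example}.

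\section{Preliminaries}\label{sec:prelim}

\subsection*{Coarse geometry of subgroups}
Finitely generated groups carry word metrics, and their subgroups carry the subspace metric. We write $N_r(Y)$ for the closed $r$-neighbourhood of $Y$, and $Y\preceq Z$ if $Y\subseteq N_r(Z)$ for some $r$. We use the following facts about subgroups $S,T,H$ without comment; see \cite[\S2]{MSW2} and \cite[\S3]{Mar}.
\begin{itemize}
\item If $Y\preceq S$ and $Y\preceq T$, then $Y\preceq S\cap T$. In particular, $S\preceq T$ if and only if $S\cap T$ has finite index in $S$.
\item The sets $gS$ and $gSg^{-1}$ are at finite Hausdorff distance.
\item If $H$ is almost normal, there is a $K_0$ such that $\dH(gH,g'H)\leq K_0\,d(g,g')$ for all $g,g'$.
\end{itemize}

\subsection*{Chains and finiteness properties}
For a metric space $Y$, let $C_i(Y)$ be the $\bZ_2$-vector space with basis the \emph{simplices} $(y_0,\dots,y_i)\in Y^{i+1}$, with the usual boundary and augmentation. The simplices of diameter at most $r$ span a subcomplex $C^r(Y)$, with unreduced homology $H^r_*(Y)$. We call $r$ the \emph{scale}. A chain is \emph{supported} in a set if all of its vertices lie there.

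If $S$ is a subgroup, then each $C^r_i(S)$ is a finitely generated free $\bZ_2S$-module. For a cycle $z\in C^s_j(S)$, let $\Stab_s(z)\leq S$ be the stabiliser of its class in $H^s_j(S)$. This subgroup increases with $s$.

\begin{lem}\label{lem:mobility}
Let $S$ act on a set containing $\xi$, and let $Y\subseteq S$. If $\{y^{-1}\xi\mid y\in Y\}$ is finite, then $Y\preceq\Stab(\xi)$. In particular, $Y\preceq\Stab_s(z)$ if there is an $R$ such that for each $y\in Y$, the cycle $z$ is homologous in $C^s(S)$ to one supported in $N_R(y)$.
\end{lem}
\begin{proof}
If $y^{-1}\xi=y_0^{-1}\xi$ then $y\in\Stab(\xi)y_0$, so $Y$ lies in finitely many right cosets of $\Stab(\xi)$. For the last statement, only finitely many $j$-chains are supported in $N_R(1)$.
\end{proof}

A linear map $\phi$ between chain groups of subsets of one metric space has \emph{displacement at most $D$} if $\phi(\sigma)$ is supported in $N_D(\sigma)$ for each simplex $\sigma$. It has \emph{finite displacement} if there is such a $D$ in each degree. A \emph{standard map} is an augmentation-preserving chain map of finite displacement. By coning, any two standard maps $C^r(Y)\to C(Z)$ differ by a chain homotopy of finite displacement.

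A family of spaces is \emph{uniformly acyclic} if for all $i,r,R$ there are $s=s(i,r)$ and $R'=R'(i,r,R)$ with the following property: for each $Y$ in the family and $y\in Y$, every reduced $i$-cycle of $C^r(Y)$ supported in $N_R(y)$ bounds a chain of $C^s(Y)$ supported in $N_{R'}(y)$. This is preserved by coarse equivalences with common control functions. For a finitely generated group $S$, the following are equivalent \cite{Bro,KK}; see also \cite[\S\S2--3]{Mar19}:
\begin{itemize}
\item $S$ is of type $FP_\infty$;
\item $S$ is uniformly acyclic;
\item for all $j\geq1$ and $r$, the map $H^r_j(S)\to H^s_j(S)$ is zero for some $s$.
\end{itemize}

We will repeatedly use a controlled form of the acyclic carrier lemma.

\begin{lem}\label{lem:carrier}
Let $M$ be a non-negative chain complex with a basis of \emph{cells}, augmented by sending each 0-cell to 1. To each cell $\kappa$ assign a point $y_\kappa$ and a subset $Y_\kappa$ of some metric space, the subsets belonging to a uniformly acyclic family. Suppose that $Y_\kappa$ meets $N_R(y_\kappa)$, and that $Y_{\kappa'}\subseteq Y_\kappa$ and $d(y_{\kappa'},y_\kappa)\leq R$ whenever $\kappa'$ occurs in $\partial\kappa$. Say that $\Phi$ is \emph{$(s,D)$-carried} if $\Phi(\kappa)\in C^s(Y_\kappa\cap N_D(y_\kappa))$ for all $\kappa$. In any fixed finite range of degrees:
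\begin{enumerate}
\item there is an $(s,D)$-carried augmentation-preserving chain map, where $s$ depends only on the family, and $D$ only on the family and $R$;
\item for any $s,D$, two such maps differ by an $(s',D')$-carried chain homotopy, where $s'$ depends only on the family and $s$.
\end{enumerate}
\end{lem}
\begin{proof}
Send each 0-cell $\kappa$ to a point of $Y_\kappa\cap N_R(y_\kappa)$. Inductively, $\Phi(\partial\kappa)$ is a reduced cycle in $Y_\kappa$ of controlled scale, supported in a controlled ball about $y_\kappa$. Let $\Phi(\kappa)$ be the filling given by uniform acyclicity. For a homotopy $\eta$ between $\Phi$ and $\Phi'$, fill $\Phi(\kappa)+\Phi'(\kappa)+\eta(\partial\kappa)$ in the same way. At each step the new scale depends on the previous scale and not on the radius.
\end{proof}

\subsection*{Coarse Poincar\'e duality groups}
The cohomology $H^*(S,\bZ_2S)$ is computed by \emph{coarse cochains}, i.e.\ linear maps $C_i(S)\to\bZ_2$ that are non-zero on only finitely many simplices of each scale. A group $S$ of type $FP_\infty$ is \emph{coarse $PD_n$} if this cohomology is $\bZ_2$ in degree $n$ and zero otherwise. Finite groups are coarse $PD_0$. This agrees with the definition in \cite{KK} by \cite{Mar24}, from which we take the following special case of Theorem A.

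\begin{thm}[\cite{Far,Mar24}]\label{thm:farrell}
Let $S$ be of type $FP_\infty$ with $H^i(S,\bZ_2S)=0$ for $i<n$. If $H^n(S,\bZ_2S)$ has a non-zero finite-dimensional invariant subspace, then $S$ is coarse $PD_n$.
\end{thm}

When $S$ is of type $FP_\infty$, factoring through a resolution by finitely generated free modules gives an equivariant chain map
\begin{equation}\label{eqn:alpha}
\alpha:C(S)\to C(S),
\end{equation}
equivariantly homotopic to the identity, whose image has bounded scale in each degree.

\section{Dimension}\label{sec:dim}

The following is a variant of the coarse cohomological dimension of \cite{Mar24}, in which scales are treated one at a time.

\begin{defn}\label{defn:dim}
We write $\dim Y\leq n$ if for every $r$, there is a standard map $\rho:C^r(Y)\to C(Y)$ that vanishes in degrees greater than $n$.
\end{defn}

\begin{lem}\label{lem:dim}
Dimension is monotone under coarse embeddings. The dimension of a group is at most its asymptotic dimension and at most its virtual cohomological dimension. A finitely generated group of dimension zero is finite.
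\end{lem}
\begin{proof}
Given a coarse embedding $f:Y\to Z$, choose $\pi:Z\to Y$ with $d(f\pi(z),z)\leq d(z,f(Y))+1$. A map $\rho$ for $Z$ at a large enough scale gives the map $\pi\rho f$ for $Y$.

If $Y$ has asymptotic dimension at most $n$, partition it into uniformly bounded sets so that each set of diameter $r$ meets at most $n+1$ of them. Choose a point in each piece and totally order these points. Let $\rho$ replace each vertex of a simplex by the point of its piece, give zero if there is a repetition, and otherwise list the points in order. If $G$ has a projective resolution $P$ of length $n$, let $\rho$ be a composite of equivariant maps $C(G)\to P\to C(G)$.

If $\rho$ vanishes in degree one and $C^r(G)$ is connected, then $\rho(g)$ is a non-zero chain that is independent of $g$ and supported uniformly near $g$. Hence $G$ is finite.
\end{proof}

Our first criterion is the main step in the proof of Theorem \ref{thm:main}. It is essential that $r$ does not depend on $s$.

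\begin{prop}\label{prop:drop}
Let $S$ be a finitely generated group of infinite type with $\dim S=n<\infty$. There are $j\geq1$ and $r$ such that for every $s\geq r$, some cycle $z\in C^r_j(S)$ satisfies $\dim\Stab_s(z)\leq n-j$.
\end{prop}
\begin{proof}
Call $j\geq1$ \emph{essential} if there is an $r$ such that $H^r_j(S)\to H^t_j(S)$ is non-zero for all $t\geq r$. Some degree is essential, as $S$ is of infinite type. No degree above $n$ is essential, as $\rho$ is homotopic to the inclusion with finite displacement. Let $j$ be the largest essential degree and let $r$ be as in the definition.

Given $s$, choose $s=s_0=s_1\leq s_2\leq\dots\leq s_n$ such that $H^{s_i}_{j+i}(S)\to H^{s_{i+1}}_{j+i}(S)$ is zero for $1\leq i<n$. Let $\rho$ be a standard map on $C^{s_n}(S)$ that vanishes above degree $n$. Choose $t\geq s_n$ so that $\rho$, and its homotopy to the inclusion in degrees at most $j$, take values in $C^t(S)$. There are a cycle $z\in C^r_j(S)$ and a cocycle $\zeta:C^t_j(S)\to\bZ_2$ with $\zeta(z)=1$. Set $T=\Stab_s(z)$.

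We construct $T$-equivariant maps
\[\Phi:C_i(T)\to C^{s_i}_{j+i}(S),\qquad 0\leq i\leq n,\]
that commute with $\partial$. As $C_i(T)$ is free, it suffices to define them on orbit representatives. Put $\Phi(g)=gz$. For an edge $(g,g')$, the cycle $gz+g'z$ bounds at scale $s$ by the definition of $T$. For a simplex $\sigma$ of dimension $i\geq2$, the cycle $\Phi(\partial\sigma)$ bounds at scale $s_i$ by the choice of $s_i$. Equivariance ensures that $\Phi$ has finite displacement on each $C^u(T)$.

The cap product
\[c_\zeta:C^t_{j+i}(S)\to C_i(S),\qquad (x_0,\dots,x_{j+i})\mapsto\zeta(x_i,\dots,x_{j+i})\,(x_0,\dots,x_i),\]
commutes with $\partial$ because $\zeta$ is a cocycle. Let $\pi:S\to T$ be a closest point projection and set $\Theta=\pi c_\zeta\rho\Phi$. This vanishes in degrees $n-j<i\leq n$, so it extends by zero to a chain map $C(T)\to C(T)$. It has finite displacement on each $C^u(T)$. For $g\in T$, the cycles $\rho(gz)$, $gz$ and $z$ are homologous at scale $t$, so the augmentation of $\Theta(g)$ is $\zeta(z)=1$. Thus $\dim T\leq n-j$.
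\end{proof}

For the next two results we need a simple observation. Suppose that $\beta$ is a standard map vanishing above degree $n\geq1$, and that $\beta=e\partial$ in degree $n$ for some finite displacement map $e:C_{n-1}\to C_n$. Extend $e$ by zero to the other degrees. Then
\begin{equation}\label{eqn:lower}
\beta+\partial e+e\partial\ \text{ is a standard map vanishing above degree }n-1.
\end{equation}

\begin{prop}\label{prop:index}
Let $T\leq S$ be groups of type $FP_\infty$ with $\dim S=n<\infty$. If $T$ has infinite index in $S$, then some finite intersection of $S$-conjugates of $T$ has dimension less than $n$.
\end{prop}
\begin{proof}
Since $S$ is infinite, $n\geq1$. We work in degrees at most $n+1$. The left cosets of $T$, together with $S$, form a uniformly acyclic family. Lemma \ref{lem:carrier} therefore gives a scale $s$ with the following property. For any subgroup $U\leq S$, any $r$ and any coset with $U\preceq gT$, there is a standard map $C^r(U)\to C^s(gT)$, and the maps for two such cosets differ by a finite displacement homotopy in $C^s(S)$.

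Let $\rho$ be a standard map on $C^s(S)$ vanishing above degree $n$, with displacement at most $D$. Choose distinct cosets $g_1T,\dots,g_mT$ with $m>|N_D(1)|$. As they are disjoint, no point is within $D$ of all of them. Let $U=\bigcap_ig_iTg_i^{-1}$ and fix $r$. Take maps $\phi_i:C^r(U)\to C^s(g_iT)$ as above, and homotopies $\eta_i$ from $\phi_1$ to $\phi_i$. In degree $n$ we have $\rho\partial\eta_i=\partial\rho\eta_i=0$, and so
\[\rho\phi_1=\rho\phi_i+\rho\eta_i\partial.\]
For each $n$-simplex $\sigma$ of $S$, choose $i(\sigma)$ such that $\sigma$ is not supported in $N_D(g_{i(\sigma)}T)$. Then $\sigma$ never occurs in the image of $\rho\phi_{i(\sigma)}$. Define $e:C^r_{n-1}(U)\to C_n(S)$ by requiring each $\sigma$ to have the same coefficient in $e(\tau)$ as in $\rho\eta_{i(\sigma)}(\tau)$. This map has finite displacement, and $\rho\phi_1=e\partial$ in degree $n$. Applying (\ref{eqn:lower}) and projecting to $U$, we see that $\dim U\leq n-1$.
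\end{proof}

\begin{lem}\label{lem:nonvanishing}
If $S$ is of type $FP_\infty$ and $\dim S=n<\infty$, then $H^n(S,\bZ_2S)\neq0$.
\end{lem}
\begin{proof}
This is clear if $n=0$. Otherwise take $\alpha$ as in (\ref{eqn:alpha}), with image in $C^s(S)$ in degrees at most $n+1$, and take $\rho$ on $C^s(S)$ vanishing above degree $n$. For an $n$-simplex $\sigma$, let $\rho_\sigma$ be the coefficient of $\sigma$ in $\rho$. Then $\rho_\sigma\alpha$ is a coarse cocycle. As $\rho$ has finite displacement, there are finitely many pairs $(\sigma,\rho_\sigma)$ with $\rho_\sigma\neq0$, up to translation. If $H^n(S,\bZ_2S)=0$, we can thus write $\rho_\sigma\alpha=e_\sigma\partial$, using finitely many pairs $(\sigma,e_\sigma)$ with $e_\sigma\neq0$ up to translation. The map $e(\tau)=\sum_\sigma e_\sigma(\tau)\sigma$ has finite displacement at every scale, and $\rho\alpha=e\partial$ in degree $n$. Now (\ref{eqn:lower}) gives the contradiction $\dim S<n$.
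\end{proof}

\section{QI rigidity of almost normal subgroups}\label{sec:main}

We deduce Theorem \ref{thm:main} from a more general statement, which will also be used for products.

\begin{defn}\label{defn:sliding}
A non-empty subset $E$ of a finitely generated group $G$ is \emph{sliding} if:
\begin{enumerate}
\item $gE\preceq E$ for every $g\in G$;
\item for every subgroup $S$ with $E\preceq S$ and all $j,r\geq0$, there is an $s\geq r$ such that $E\preceq\Stab_s(z)$ for every cycle $z\in C^r_j(S)$.
\end{enumerate}
\end{defn}

Here $\Stab_s(z)$ is computed in $S$. The union of two sliding sets is sliding.

\begin{thm}\label{thm:hull}
Let $E$ be a sliding subset of a finitely generated finite-dimensional group $G$. There is an almost normal subgroup $S$ of type $FP_\infty$ such that $E\preceq S$, and $S\preceq S'$ for every subgroup $S'$ with $E\preceq S'$.
\end{thm}
We call $S$ a \emph{hull} of $E$.
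\begin{proof}
Let $\cF$ be the set of subgroups $S'$ with $E\preceq S'$. It is closed under finite intersections, and under conjugation by Definition \ref{defn:sliding}(1). Let $n$ be the least dimension of a member of $\cF$.

We claim that every $S'\in\cF$ of dimension $n$ contains a member of $\cF$ of type $FP_\infty$. The stabiliser of the class of the vertex $1$ in $H^s_0(S')$ is the subgroup $S_0$ generated by $S'\cap N_s(1)$. For large $s$ this finitely generated subgroup lies in $\cF$, so has dimension $n$. If it were of infinite type, Proposition \ref{prop:drop} and Definition \ref{defn:sliding}(2) would give a member of $\cF$ of smaller dimension. This proves the claim.

Fix $S\in\cF$ of dimension $n$ and type $FP_\infty$, and let $S'\in\cF$. By the claim, $S\cap S'$ contains some $T\in\cF$ of type $FP_\infty$. All finite intersections of conjugates of $T$ lie in $\cF$, so $T$ has finite index in $S$ by Proposition \ref{prop:index}. Thus $S\preceq S'$. Letting $S'$ range over the conjugates of $S$ shows that $S$ is almost normal.
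\end{proof}

\subsection*{Sliding along fibres}
Let $G$ and $G'$ be quasi-isometric finitely generated groups, of any dimension, and let $H\leq G$ be almost normal of type $FP_\infty$. For sufficiently large $K$ and $A$, let $\mathcal Q$ be the set of $(K,A)$-quasi-isometries $f:G\to G'$ with $d(f(1),1)\leq A$, and put
\[E=E_{K,A}(H,G')\coloneqq\bigcup_{f\in\mathcal Q}f(H).\]
Composing with left translations, we see that every $(K,A)$-quasi-isometry $f$ satisfies
\begin{equation}\label{eqn:E}
f(gH)\subseteq xE\quad\text{whenever }d(f(g),x)\leq A.
\end{equation}

Suppose that $S\leq G'$ and $E\preceq S$. Each $f\in\mathcal Q$ then induces a coarse fibration of $S$, as follows. Let $\pi:G'\to S$ be a closest point projection. For $x\in S$ choose $g_x$ with $d(f(g_x),x)\leq A$, taking $g_1=1$, and set
\[F_x=\{x\}\cup\pi f(g_xH).\]
By (\ref{eqn:E}), $F_x$ is uniformly Hausdorff close to $f(g_xH)$. Hence there is an $L$, independent of $f$, such that
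\begin{equation}\label{eqn:parallel}
\dH(F_x,F_{x'})\leq L\,d(y,y')+L\quad\text{for all }y\in F_x,\ y'\in F_{x'}.
\end{equation}
For a simplex $\sigma=(x_0,\dots,x_i)$ of $C^r(S)$, put $Y_\sigma=F_{x_0}\cup\dots\cup F_{x_i}$. For fixed $r$, these sets are coarsely equivalent to $H$, uniformly in $\sigma$ and $f$. They therefore form a uniformly acyclic family.

\begin{prop}\label{prop:sliding}
The set $E$ is sliding.
\end{prop}
\begin{proof}
Let $u\in G'$ and $f\in\mathcal Q$. There is a $g\in G$, of length bounded in terms of $u$, with $d(f(g),u^{-1})\leq A$. Then $uf(gH)\subseteq E$ by (\ref{eqn:E}), and $\dH(uf(H),uf(gH))$ is bounded independently of $f$. Thus $uE\preceq E$.

Now let $E\preceq S$ and let $z\in C^r_j(S)$ be a cycle supported in $N_R(1)$. Fix $f\in\mathcal Q$ and $y\in F_1$. We apply Lemma \ref{lem:carrier} to $C^r(S\cap N_R(1))$, with carriers $Y_\sigma$ and with $y_\sigma=y$ for every $\sigma$. By (\ref{eqn:parallel}), $d(y,Y_\sigma)\leq LR+L$. We obtain a chain map $\Phi$ whose scale is independent of $R$, $f$ and $y$, and whose image is supported in $N_D(y)$ for some $D$ independent of $f$ and $y$. The inclusion is also carried by the $Y_\sigma$, with a radius that depends on $y$. By the second part of the lemma, $z$ and $\Phi(z)$ are homologous at a scale $s$ independent of $R$, $f$ and $y$. Lemma \ref{lem:mobility} now gives $E\preceq\bigcup_{f\in\mathcal Q}F_1\preceq\Stab_s(z)$.
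\end{proof}

When the fibres satisfy duality, cohomology classes slide as well.

\begin{prop}\label{prop:cosliding}
Suppose that $H$ is a coarse Poincar\'e duality group, and that $S\leq G'$ is of type $FP_\infty$ with $E\preceq S$. Then $E\preceq\Stab(\xi)$ for every $\xi\in H^i(S,\bZ_2S)$.
\end{prop}
\begin{proof}
We work in degrees at most $i+1$. Let $w$ be a coarse cocycle representing $\xi$, and choose $r$ so that the map $\alpha$ of (\ref{eqn:alpha}) has image in $C^r(S)$. A coarse cocycle is then trivial if its restriction to $C^r(S)$ is the coboundary of a finitely supported cochain. Fix $f\in\mathcal Q$ and $h\in H$, and write $\iota=\pi f|_H$. By Lemma \ref{lem:mobility}, it is enough to alter $w|_{C^r(S)}$ by such a coboundary so that it is supported uniformly near $\iota(h)$. Here \emph{uniformly} means independently of $f$ and $h$.

Let $P$ be a resolution of $\bZ_2$ by finitely generated free $\bZ_2H$-modules with $P_0=\bZ_2H$. Its cells are the translates $\tau=h_\tau\tau_0$ of the free generators $\tau_0$. For $R_1$ to be chosen, let $N=S\cap N_{R_1}(F_1)$. Apply Lemma \ref{lem:carrier} to $P\otimes C^r(N)$, assigning the set $Y_\sigma$ and the point $\iota(h_\tau)$ to the cell $\tau\otimes\sigma$. We get a chain map $\Phi$ with
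\[\Phi(\tau\otimes\sigma)\in C^s\big(Y_\sigma\cap N_D(\iota(h_\tau))\big),\]
where $s\geq r$ and $D$ are uniform and $s$ does not depend on $R_1$. Let $s'\geq s$ be the scale given by the second part of the lemma, and let $w|_{C^{s'}(S)}$ be supported in $N_R(1)$. Now set $R_1=LR+L+r$. By (\ref{eqn:parallel}), a simplex $\sigma$ of $C^r(S)$ lies in $N$ whenever $Y_\sigma$ meets $N_R(1)$.

Let $P^*$ be the complex of finitely supported cochains on $P$. Choose a finite-dimensional subcomplex $W\subseteq P^*$, independent of $f$, containing the dual $\tau^*$ of each cell of degree at most $i$ with $\iota(h_\tau)\in N_{R+D}(1)$. The total cohomology of $P^*$ is $\bZ_2$, so $h$ acts trivially on it. As we work over a field, the inclusion $W\to P^*$ and its translate by $h$ are therefore chain homotopic, by some $k$. Extend $k$ to a linear map of $P^*$ that vanishes on all but finitely many dual cells, and let $k^t$ be its transpose. Then $\theta=1+\partial k^t+k^t\partial$ is an augmentation-preserving chain map of $P$. It fixes all but finitely many cells, and
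\begin{equation}\label{eqn:theta}
\tau^*\theta=(h\tau)^*\quad\text{whenever }\tau^*\in W.
\end{equation}

Let $\lambda:C^r(N)\to C(H)\to P$ be given by a uniform coarse inverse $N\to H$ of $\iota$, followed by a fixed equivariant map of resolutions. Let $\Delta$ be the Alexander--Whitney diagonal and set
\[\Psi=\Phi\circ(\theta\lambda\otimes1)\circ\Delta:C^r(N)\to C^s(S).\]
This is a standard map with $\Psi(\sigma)\in C^s(Y_\sigma)$. Hence it differs from the inclusion by a finite displacement homotopy $\eta$ with $\eta(\sigma)\in C^{s'}(Y_\sigma)$. The cochain $w\eta$ is finitely supported, and $w+w\Psi=w\eta\partial$ on $C^r(N)$. Extend $w\Psi$ and $w\eta$ by zero. The identity then holds on all of $C^r(S)$, since $Y_\sigma$ misses $N_R(1)$ when $\sigma$ does not lie in $N$.

Finally, suppose $w\Psi(\sigma)\neq0$. For some face $\sigma'$ of $\sigma$, the chain $\theta\lambda(\sigma')$ contains a cell $\tau$ with $\tau^*\in W$. By (\ref{eqn:theta}), $\lambda(\sigma')$ contains $h\tau$. Thus $\sigma$ is uniformly near $\iota(h)$.
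\end{proof}

\subsection*{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a subgroup \emph{good} if it is almost normal and of type $FP_\infty$, or for the second version of the theorem, almost normal and coarse Poincar\'e duality. Note that $G'$ is finite-dimensional by Lemma \ref{lem:dim}.

Let $E\subseteq G'$ be a finite union of sets $E_{K,A}(H,G')$ with $H$ good. It is sliding by Proposition \ref{prop:sliding}, and we claim that its hull $S$ is good. In the first version this is part of Theorem \ref{thm:hull}. In the second, Proposition \ref{prop:cosliding} and the minimality of $S$ show that every class in $H^*(S,\bZ_2S)$ has finite orbit. This cohomology is non-zero by Lemma \ref{lem:nonvanishing}, so Theorem \ref{thm:farrell} applies in its lowest non-zero degree.

The trivial subgroup is good, so we may choose a good subgroup $H_0\leq G$ of maximal dimension. Let $H\leq G$ be good. Taking $G'=G$ above, we find a good $S$ with $H_0\cup H\preceq S$. Then $\dim S=\dim H_0$. The subgroup $T=H_0\cap S$ has finite index in $H_0$, so it is of type $FP_\infty$ and all finite intersections of its conjugates have dimension $\dim S$. By Proposition \ref{prop:index}, $T$ has finite index in $S$. Thus $H\preceq H_0$, proving (1).

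Let $H_0'\leq G'$ be the corresponding subgroup. By the claim, $E_{K,A}(H_0,G')\preceq H_0'$. So (\ref{eqn:E}) gives a $C$ such that $f(gH_0)\subseteq N_C(f(g)H_0')$ for every $g$ and every $(K,A)$-quasi-isometry $f$. The same statement for a coarse inverse of $f$ gives $f(g)H_0'\subseteq N_C(f(gH_0))$, after increasing $C$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:extension}]
Let $S$ be $\Rad(G)$ or $\Rad_{PD}(G)$. As $H\preceq S$, we may replace $S$ by the finite index overgroup $SH$. Then $\overline S=S/H$ is almost normal in $Q$, and it is of type $FP_\infty$ since $S$ and $H$ are \cite[\S2]{Bie}. If $H$ is coarse $PD_m$, the Lyndon--Hochschild--Serre spectral sequence gives $H^{i+m}(S,\bZ_2S)\cong H^i(\overline S,\bZ_2\overline S)$. So in the second case $\overline S$ is a coarse Poincar\'e duality group. In both cases $\overline S$ is finite.
\end{proof}

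\begin{proof}[Proof of Theorem \ref{thm:ends}]
As $e(G/H)\geq2$, there are disjoint sets $U_1,U_2\subseteq G$, each containing arbitrarily large balls, and a constant $a$ such that every edge of the Cayley graph leaving $U_1$ or $U_2$ lies in $N_a(H)$. Indeed, take the preimages of two unbounded complementary components of a finite subset of $G/H$. Choose $j\geq1$ and $r$ such that $H^r_j(G)\to H^t_j(G)$ is non-zero for all $t\geq r$.

We claim that for every $s\geq r$ there are cycles $z_1,z_2\in C^r_j(G)$ with
\begin{equation}\label{eqn:twocycles}
\Stab_s(z_1)\cap\Stab_s(z_2)\preceq H.
\end{equation}
Choose $t\geq s$ so that every $j$-cycle of $C^s(N_{a+s}(H))$ bounds at scale $t$. By translating, we find cycles $z_i\in C^r_j(U_i)$ that are non-zero in $H^t_j(G)$. Suppose $z_i+gz_i=\partial c$ with $c\in C^s(G)$, and that $gz_i$ misses $U_i$. Let $c'$ be the part of $c$ supported in $U_i$. Then $z_i+\partial c'$ is supported in $N_{a+s}(H)$, so $z_i$ bounds at scale $t$, a contradiction. Hence $\Stab_s(z_i)\preceq U_i$, which gives (\ref{eqn:twocycles}). In particular, every sliding subset of $G$ lies in a neighbourhood of $H$.

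Let $f:G\to G'$ be a $(K,A)$-quasi-isometry with coarse inverse $\overline f$. We may assume $f(1)=1$. Put $E=E_{K,A}(H,G')$. By Proposition \ref{prop:sliding}, there is an $s'$ such that $E\preceq\Stab_{s'}(fz)$ for every cycle $z\in C^r_j(G)$. Choose $s$ so that $\overline f$ takes $C^{s'}(G')$ into $C^s(G)$, and $\overline ff$ is homotopic to the inclusion $C^r(G)\to C^s(G)$. Take $z_1,z_2$ as in (\ref{eqn:twocycles}) and let
\[H'=\Stab_{s'}(fz_1)\cap\Stab_{s'}(fz_2).\]
For $u\in H'$, the cycle $z_i$ is homologous at scale $s$ to $\overline f(u\cdot fz_i)$, which is supported in a ball of fixed radius about $\overline f(u)$. Lemma \ref{lem:mobility} and (\ref{eqn:twocycles}) give $\overline f(H')\preceq H$. Therefore
\[H'\preceq f(H)\subseteq E\preceq H'.\]
Thus $H'$ is coarsely equivalent to $H$, so is of type $FP_\infty$, and it is almost normal by Definition \ref{defn:sliding}(1). Each set $E_{K',A'}(H',G)$ is sliding, so lies in a neighbourhood of $H$. Applying (\ref{eqn:E}) to $f$ and to $\overline f$ shows that $f$ is fibre-preserving.
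\end{proof}

\begin{exmp}
The lamplighter group $\bZ_2\wr\bZ$ is of infinite type, and its infinite finitely generated almost normal subgroups have finite index. So $\Rad(\bZ_2\wr\bZ)$ is finite. The preceding proof, with $H$ trivial, shows the same for every finitely generated, infinite-ended, finite-dimensional group of infinite type. Any of these groups can serve as $Q$ in Corollary \ref{cor:extension}, or as a factor in Theorem \ref{thm:products}.
\end{exmp}

\subsection*{Surface group extensions}
We use Mosher's classification of fibre-preserving quasi-isometries \cite{Mos2}, in the following form. It is proved in \cite[Appendix A]{Mar}, where the remaining hypotheses on $L$ serve only to show that fibres are preserved.

\begin{thm}[\cite{Mos2,Mar}]\label{thm:mosher}
Let $L\leq\MCG(\Sigma)$ be finitely generated, irreducible and not virtually cyclic. Suppose that for all $K,A$ there is a $C$ such that every $(K,A)$-quasi-isometry of $\Gamma_L$ is $C$-fibre-preserving with respect to $\pi_1(\Sigma)$. Then the conclusion of Theorem \ref{thm:surface} holds.
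\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
The group $\Gamma_L$ embeds in the mapping class group of the once-punctured surface, so has finite virtual cohomological dimension. By Corollary \ref{cor:extension}, $\Rad_{PD}(\Gamma_L)$ is commensurable to $\pi_1(\Sigma)$. As $\bZ$ is coarse $PD_1$, $L$ is not virtually cyclic. Theorem \ref{thm:main} now verifies the hypothesis of Theorem \ref{thm:mosher}.
\end{proof}

\section{Quasi-isometries of products}\label{sec:products}

A map $\psi:X\to X$ is an \emph{$L$-deformation} if there are maps $\mathrm{id}=\psi_0,\psi_1,\dots,\psi_m=\psi$ such that for all $x,y$ and $i$,
\[d(\psi_i(x),\psi_i(y))\leq Ld(x,y)+L\quad\text{and}\quad d(\psi_{i-1}(x),\psi_i(x))\leq L.\]
There is no bound on $m$. We say that $X$ is \emph{stiff} if for each $L$, all $L$-deformations lie within a common distance of the identity. Stiffness is a quasi-isometry invariant. By working one coordinate at a time, we see that a product is stiff if and only if its factors are.

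\begin{prop}\label{prop:stiff}
A finitely generated finite-dimensional group $G$ with $\Rad(G)$ finite is stiff.
\end{prop}
\begin{proof}
Let $E$ be the set of points $\psi(1)$, where $\psi$ is an $L$-deformation. Conjugating by a left translation preserves $L$-deformations. Hence $\psi(x)\in xE$ for all $x$, and $gE\preceq E$ for all $g$.

Suppose $E\subseteq N_R(S)$ for a subgroup $S$, and let $\pi:G\to S$ be a closest point projection. Each $\psi_i$ takes $S$ into $N_R(S)$, so $\pi\psi|_S$ is an $(L+2R)$-deformation of $S$. Thus a cycle $z\in C^r_j(S)$ is homologous to $\pi\psi(z)$ at a scale $s$ depending only on $r$, $L$ and $R$. The latter cycle lies in a ball about $\pi\psi(1)$ whose radius is independent of $\psi$. By Lemma \ref{lem:mobility}, $E\preceq\Stab_s(z)$. So $E$ is sliding, and Theorem \ref{thm:hull} gives $E\preceq\Rad(G)$. Hence $E$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:products}]
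By Proposition \ref{prop:stiff}, $A$ and $B$ are stiff. We write $\approx$ for equality up to an error that is independent of all variables. Let $f=(f_1,f_2)$ have coarse inverse $\overline f$, and define $x\circ y=\overline f(f_1(x),f_2(y))$. This operation on $A\times B$ is coarse Lipschitz and satisfies
\begin{equation}\label{eqn:band}
x\circ x\approx x,\qquad(x\circ y)\circ(x'\circ y')\approx x\circ y'.
\end{equation}

For $a,a'\in A$, consider the map that sends $b$ to the $B$-coordinate of $(a,b)\circ(a',b)$. Moving $a'$ along a path to $a$ shows that this is an $L$-deformation of $B$, with $L$ independent of $a$ and $a'$. Stiffness gives
\[(a,b)\circ(a',b)\approx(a\circ_ba',b),\]
where $a\circ_ba'$ is the $A$-coordinate of the left side. It is coarse Lipschitz in all three variables, and the operations $\circ_b$ satisfy (\ref{eqn:band}) uniformly.

Fix $b_0\in B$ and write $*$ for $\circ_{b_0}$. Moving $b$ along a path to $b_0$ shows that $a\mapsto(a*v)\circ_b(v*a)$ is a deformation of $A$, uniformly in $v$ and $b$. So $(a*v)\circ_b(v*a)\approx a$. Substituting $a=c*c'$ and $v=c'*c$, and using (\ref{eqn:band}), we obtain $c\circ_bc'\approx c*c'$.

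Fix $a_0\in A$ and put $A_1=A*a_0$ and $A_2=a_0*A$. By (\ref{eqn:band}), $a\mapsto(a*a_0,a_0*a)$ is a quasi-isometry $A\to A_1\times A_2$ with coarse inverse $*$. In these coordinates,
\[(a_1,a_2,b)\circ(a_1',a_2',b)\approx(a_1,a_2',b).\]
Since $f_1(x\circ y)\approx f_1(x)$ and $f_2(x\circ y)\approx f_2(y)$, the map $f_1$ is coarsely independent of the $A_2$-coordinate, and $f_2$ of the $A_1$-coordinate. The same argument gives a quasi-isometry $B\to B_1\times B_2$ with the corresponding property. Thus $f$ is at bounded distance from a product of maps $A_1\times B_1\to A'$ and $A_2\times B_2\to B'$. These are quasi-isometries because $f$ is.
\end{proof}

An unbounded space is \emph{indecomposable} if it is not quasi-isometric to a product of two unbounded spaces.

\begin{cor}\label{cor:unique}
Let $\prod_iX_i$ and $\prod_lX'_l$ be finite products of indecomposable connected graphs, quasi-isometric to a group $X$ as in Theorem \ref{thm:products}. After permuting the factors, any quasi-isometry $f$ between them is at bounded distance from a product of quasi-isometries $X_i\to X_i'$.
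\end{cor}
\begin{proof}
Apply Theorem \ref{thm:products} with $A=X_i$ and $A'=X_l'$. One of $A_1$ and $A_2$ is bounded. So either the $l$th coordinate of $f$ is coarsely independent of $x_i$, or all the other coordinates are. Exactly one coordinate $l(i)$ therefore depends on $x_i$, and $f$ splits into quasi-isometries $\prod_{l(i)=l}X_i\to X_l'$. As $X_l'$ is indecomposable, $i\mapsto l(i)$ is a bijection.
\end{proof}

\section{A counterexample of finite type}\label{sec:example}

The following construction is modelled on Salter's surface bundles with many fibrings \cite{Sal}. It rests on the fact that the two projections of a square agree on its diagonal.

\begin{proof}[Proof of Theorem \ref{thm:example}]
By \cite{BM}, there is a torsion-free simple group $\Lambda$ acting freely and cocompactly on a product $T\times T'$ of regular trees of valence at least three, preserving the factors. The stabiliser $F$ of a vertex $v\in T'$ is a non-abelian free group acting freely and cocompactly on $T$. Let $W=(F\times F)\rtimes\langle\sigma\rangle$, where the involution $\sigma$ exchanges the factors. For a homomorphism $\chi:F\to\bZ$, form the amalgam
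\[G_\chi=W*_F\Lambda,\qquad\text{identifying }g\in F\text{ with }(g,g)\sigma^{\chi(g)}\in W.\]

Since $\sigma$ fixes the diagonal of $T\times T$ pointwise, $G_\chi$ acts properly and cocompactly on a tree of spaces $X_\chi$. The vertex spaces are copies of $T\times T$ and $T\times T'$. The edge spaces are copies of $T\times[0,1]$, attached along translates of the diagonal and of $T\times\{v\}$. This is a contractible 2-complex. For every $\chi$, the set $\{(g,1),(g,1)\sigma\mid g\in F\}$ is a left transversal for the edge group in $W$. Fix also a transversal in $\Lambda$, and index the edge spaces by normal forms in these transversals. Each attaching map is then one of the two embeddings of $T$ above, followed by an element of a transversal. This description does not involve $\chi$. So the spaces $X_\chi$ are all isometric, and the groups $G_\chi$ are all quasi-isometric.

Take $\chi=0$ and let $G=\Lambda*_F(F\times F)*_F\Lambda$ be the kernel of the map $G_0\to\langle\sigma\rangle$. Projecting to first factors gives a cocompact action of $G$ on $T$ and an equivariant map $X_0\to T$. The preimage of a vertex is a tree of trees, hence a tree, and the vertex stabiliser $H$ acts on it freely and cocompactly. So $H$ is non-trivial, finitely generated and free. As $T$ is locally finite, $H$ is almost normal and $G/H$ is quasi-isometric to $T$.

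Now take $\chi$ surjective. Let $G'$ be the kernel of the map $G_\chi\to\bZ_4$ given by $(g,h)\mapsto\chi(g)+\chi(h)$, $\sigma\mapsto2$ and $\Lambda\mapsto0$. Every non-trivial torsion element of $G_0$ or $G_\chi$ is conjugate to $\sigma$, so both $G$ and $G'$ act freely on their complexes.

Let $G''\leq G'$ have finite index. It contains $F_1\times F_1$ for some finite index normal subgroup $F_1$ of $F$. It also contains the infinite simple group $\Lambda$, and hence an element $u=(g,g)\sigma$, which exchanges the two copies of $F_1$. Suppose $H'$ is a finitely generated almost normal subgroup of $G''$ that is quasi-isometric to $H$. Then $H'$ is infinite and virtually free, so has infinite index. By \cite[\S1]{Mar19}, a finitely presented group of virtual cohomological dimension two with such a subgroup acts on a tree with all vertex stabilisers commensurable to $H'$.

These stabilisers do not contain $\bZ^2$, so $F_1\times F_1$ fixes no vertex. One factor therefore contains a hyperbolic element, and by conjugating with $u$, so does the other. Commuting hyperbolic elements share an axis, and this axis is preserved by both factors. The second derived subgroup of $F_1\times F_1$ then fixes the axis pointwise. As it contains $\bZ^2$, we have a contradiction.
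\end{proof}

\end{document}
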